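\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\proof{\noindent Proof: }
\def\qed{\hfill$\Box$\medskip}

\title{Generic singular continuous spectrum for limit-periodic
Schr\"odinger operators in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The generic spectral type of $-\Delta+V$ on $\R^d$, $d\ge2$, is determined
for limit-periodic potentials. For a dense $G_\delta$ set of such
potentials, in the uniform or in the $C^\infty$ topology, both the spectrum
and the density of states are purely singular continuous. Thus the half-line
of absolutely continuous spectrum which every smooth periodic potential has
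is generically absent. The proof shows that an arbitrarily weak periodic
perturbation can concentrate nearly all of the states below a given energy
on a set of energies of small length. When the bands are folded along a
random superlattice and slightly displaced, they look locally like a Poisson
process of hyperplanes, and nearly every state lies in a small closed
valley. A sawtooth potential separates the bands in these valleys. A slowly
varying potential then confines the states to bounded regions of space.
No separation of variables or large coupling is needed.
\end{abstract}

\section{Introduction}

We study the Schr\"odinger operator
\[
 H_V=-\Delta+V \qquad\text{on } L^2(\R^d),\quad d\ge2 .
\]
Let $\mathcal P$ be the set of smooth real potentials which are periodic
with respect to $2\pi m\Z^d$ for some positive integer $m$. For
$\alpha\in\{0,1,\ldots,\infty\}$, let $\mathcal L^\alpha$ be the closure of
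$\mathcal P$ under uniform convergence of each derivative of order at most
$\alpha$. This is a complete metric space, and its elements are called
limit-periodic. The problem is to find the spectral type of $H_V$ for a
generic $V\in\mathcal L^\alpha$, in the sense of Baire.

In one dimension the answer is known. Moser \cite{M81} and Avron and Simon
\cite{AS} found Cantor spectrum among limit-periodic operators. Avila
\cite{Av}, on the lattice, and Damanik, Fillman and Lukic \cite{DFL}, on the
line, showed that the spectrum generically has measure zero and is purely
singular continuous. These proofs use the ease with which a weak
perturbation opens gaps in one dimension.

For $d\ge2$, a smooth periodic potential has purely absolutely continuous
spectrum \cite{Th}, and this spectrum contains a half-line \cite{Pa}. The
latter fact is the Bethe--Sommerfeld property. Karpeshina and Lee \cite{KL}
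proved that a half-line of absolutely continuous spectrum persists in the
plane for a class of limit-periodic potentials with very fast periodic
approximation. Karpeshina, Parnovski and Shterenberg \cite{KPS} obtained it
in every dimension for quasi-periodic trigonometric polynomials with typical
frequencies. The work closest to ours is that of Damanik, Fillman and
Gorodetski \cite{DFG}, who constructed almost periodic potentials with
Cantor spectrum of measure zero. Their examples have the form
$V_1(x_1)+\cdots+V_d(x_d)$, and such sums are nowhere dense in
$\mathcal L^\alpha$. To our knowledge, the generic spectral type had not
been determined for any $d\ge2$.

Here we prove that {\it for every $d\ge2$ and every $\alpha$, a generic
$V\in\mathcal L^\alpha$ has purely singular continuous spectrum and a
singular continuous density of states.}

Section~\ref{BF} collects the facts about band functions that we need. In
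Section~\ref{SF}, we fold the bands along a random superlattice and find
their local statistics. In Section~\ref{SC}, we separate crossing bands and
deduce that nearly all states can be placed in small valleys of simple
bands. Section~\ref{SV} shows that a slowly varying potential confines these
states. In Section~\ref{AP}, we apply the construction to limit-periodic
potentials. The Appendix proves that, for a dense set of potentials, the
bands can be displaced almost independently in different parts of the
Brillouin zone.

\section{Band Functions and the Density of States}\label{BF}

Let $V$ be smooth and periodic with respect to a lattice $\Gamma$, with
reciprocal lattice $\Gamma^*$. We use the standard Floquet theory \cite{Ku}.
With $D=-i\nabla$, the operator $H(k)=(D+k)^2+V$ acts on
$L^2(\R^d/\Gamma)$, where the cell has measure one. Its eigenvalues are
$\lambda_1(k)\le\lambda_2(k)\le\cdots$. A {\em state} is a pair $s=(n,k)$
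with $k\in\R^d/\Gamma^*$, and its energy is $\lambda(s)=\lambda_n(k)$. The
min-max principle and the triangle inequality give
\begin{equation}\label{lip}
 \Bigl|\sqrt{\lambda_n(k)+c}-\sqrt{\lambda_n(k')+c}\Bigr|\le|k-k'|,
 \qquad c\ge\|V\|_\infty .
\end{equation}
A state is {\em simple} if its eigenvalue is simple. It then has a
normalized eigenfunction $u_s$, a Bloch wave $\psi_s=e^{ik\cdot x}u_s$, and
a velocity $v_s=\nabla\lambda_n(k)$.

For a set $A$ of states, $|A|$ denotes Lebesgue measure in $k$, summed over
$n$. We call $(2\pi)^{-d}|A|$ the {\em mass} of $A$. The density of states,
$\nu_V$, is the image of mass under $\lambda$. Thomas \cite{Th} proved that
$H_V$ has no eigenvalues. Equivalently, $\nu_V$ has no atoms.

For a limit-periodic $V$, the closure of the set of its translates is a
compact group, the {\em hull}, with a Haar probability measure $dU$. The
density of states satisfies \cite{PF}
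\begin{equation}\label{hull}
 |Q|\,\nu_V(B)=\int {\rm Tr}\bigl(1_Q\,1_B(H_U)\,1_Q\bigr)\,dU
\end{equation}
for cubes $Q$ and Borel sets $B\subset\R$. Its distribution function,
$F_V(E)=\nu_V((-\infty,E])$, obeys
\begin{equation}\label{shift}
 F_{V'}(E)\le F_V\bigl(E+\|V-V'\|_\infty\bigr).
\end{equation}

We now take $\Gamma=2\pi\Z^d$, so that $k\in\T=\R^d/\Z^d$. The first lemma
is a form of Thomas's argument.

\begin{lemma}\label{seg}
For any $E$, the set of $k$ for which $E$ is an eigenvalue of $H(k)$
contains no line segment.
\end{lemma}

\proof If the set contains a segment, it contains the whole line by the
analytic Fredholm theorem. It then contains the closure of this line in
$\T$, which is a coset of a subtorus. Hence it contains a line $k+\R q$ with
$q\in\Z^d\setminus\{0\}$, and $E$ is an eigenvalue of $H(k+tq)$ for every
complex $t$. Choose ${\rm Re}\,t$ so that $(k+({\rm Re}\,t)q)\cdot q=1/2$.
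Then $|{\rm Im}\,(m+k+tq)^2|\ge|{\rm Im}\,t|$ for all $m\in\Z^d$. Thus
$H(k+tq)-E$ is invertible when ${\rm Im}\,t$ is large, a contradiction.
\qed

A simple state is {\em regular} if $v_s\ne0$. Simple bands are analytic and
are not locally constant, so almost every simple state is regular. The
regular states of energy $E$ form a smooth hypersurface. Let $\sigma_E$ be
its surface measure divided by $|v_s|$, and let $\mu_E$ be the image of
$\sigma_E$ under $s\mapsto v_s$. By the coarea formula,
$ds=d\sigma_E\,dE$ on the regular states. In particular, the total measure
$|\mu_E|$ is finite for almost every $E$.

\begin{corollary}\label{span}
The measure $\mu_E$ has bounded support and is invariant under
$v\mapsto-v$. If it is not zero, its support spans $\R^d$.
\end{corollary}

\proof The first two claims follow from (\ref{lip}) and
$\lambda_n(-k)=\lambda_n(k)$. A nonzero vector orthogonal to the support
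would be tangent to the hypersurface everywhere. The hypersurface would then
contain a segment.
\qed

A perturbation $W$ of the same period displaces a simple state, to first
order, by
\[
 f_W(s)=\langle u_s,Wu_s\rangle .
\]
We call $V$ {\em flexible} if it has the following two properties:
\begin{quote}
(i) almost every state is simple;

(ii) for each $n_0$, every bounded, measurable, even, real function of
$k\in\T$ is a limit in measure on $\{n\le n_0\}$ of functions $f_W$, with
$W$ smooth, real and $2\pi\Z^d$-periodic.
\end{quote}

\begin{lemma}\label{flex}
The flexible potentials are dense in $C^\infty(\R^d/2\pi\Z^d;\R)$.
\end{lemma}

The proof is given in the Appendix.

\section{Statistics of Folded Bands}\label{SF}

Fix a flexible $V$ and an energy $M\ge1$. Let $I$ be an interval which
begins below the spectrum and ends at $M$. Let $\mathcal S$ be the set of
states of energy less than $M+1$. By (\ref{lip}), there is a number $v_0$
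which is a Lipschitz constant, at energies below $M+2$, for the bands of
every periodic potential within uniform distance one of $V$.

\subsection{The Poisson Limit}

We combine two classical devices. The first is the random rank-one lattice
of numerical integration \cite{SJ}. The second is Dobrushin's observation
that large independent displacements make a point process Poisson
\cite{Do}.

Let $N$ be an odd prime. Divide $\T$ into even sets $P_i=Q_i\cup(-Q_i)$,
where the $Q_i$ are dyadic cubes of side $2^{-\kappa}$. Choose, uniformly
and independently,
\[
 k\in\T,\qquad a\in(\Z/N\Z)^d,\qquad E\in I,\qquad t_i\in[0,L].
\]
Put $k_l=k+la/N$ for $l\in\Z/N\Z$, and $\tau=\sum_it_i1_{P_i}$. To each state
$s=(n,k_l)\in\mathcal S$ we attach the height
\[
 y_s=N(\lambda(s)-E)+\tau(k_l).
\]
The points $(v_s,y_s)$, indexed by $(n,l)$, form a point process $\xi$ on
$\{|v|\le v_0\}\times\R$.

Each $k_l$ is uniform. Therefore, for any set $A\subset\mathcal S$ and any
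function $\lambda'$ which does not depend on $E$,
\begin{equation}\label{first}
 \E\,\#\{s=(n,k_l)\in A:\ N|\lambda'(s)-E|\le C\}\le 2C|A|/|I| .
\end{equation}
Let $\Pi$ be the process obtained by choosing $E$ uniformly in $I$ and then
taking a Poisson process of intensity $\mu_E(dv)\,dy$.

\begin{lemma}\label{poi}
For every continuous $\varphi\ge0$ with compact support,
\[
 \lim_{\kappa\to\infty}\ \limsup_{L\to\infty}\ \limsup_{N\to\infty}\
 \bigl|\E e^{-\xi(\varphi)}-\E e^{-\Pi(\varphi)}\bigr|=0 .
\]
\end{lemma}

\proof Let $K\subset\mathcal S$ be a finite union of closed dyadic cubes of
regular states. By (\ref{first}) and the coarea formula, deleting the states
outside $K$ changes both expectations by $O(|\mathcal S\setminus K|)$,
uniformly in $\kappa,L,N$. This can be made arbitrarily small, so we keep
only the states in $K$. By Fatou's lemma we may also fix $E$, and assume
that the boundaries of all dyadic cubes are $\sigma_E$-null.

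Let $K_i$ be the part of $K$ over $P_i$, and put $x_s=N(\lambda(s)-E)$. For
a continuous function $\theta\ge0$ with compact support, define
\[
 m_i(\theta)=\int_{K_i}\int_\R\theta(v_s,y)\,dy\,d\sigma_E(s),\qquad
 \theta^*(v,y)=\max_{|y'-y|\le\sqrt d\,v_0}\theta(v,y').
\]
With the sums taken over the sampled states in $K_i$, we have
\begin{align}
 \lim_N\ \E\sum_s\theta(v_s,x_s)&=m_i(\theta),\label{m1}\\
 \limsup_N\ \E\sum_{s\ne s'}\theta(v_s,x_s)\,\theta(v_{s'},x_{s'})
 &\le m_i(\theta)\,m_i(\theta^*).\label{m2}
\end{align}
Equation (\ref{m1}) follows from the coarea formula. In (\ref{m2}), pairs
with the same $l$ do not contribute for large $N$, since $K$ is a compact
set of simple states. For $l'\ne l$, the conditional distribution of
$k_{l'}$ given $k_l$ is uniform on the grid $k_l+N^{-1}\Z^d$. Replace each
grid point by a cube of side $1/N$. On this cube $x_s$ changes by at most
$\sqrt d\,v_0$, and $v_s$ by $O(1/N)$. Thus the conditional expectation of
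the sum over $s'$ is at most $m_i(\theta^*)+o(1)$, uniformly in $k_l$. This
proves (\ref{m2}). Both estimates are uniform over bounded translations of
$\theta$ in $y$.

Put $\vartheta=1-e^{-\varphi}$. Averaging first over the independent
variables $t_i$ gives $\E e^{-\xi(\varphi)}=\E\prod_iG_i$, where
\[
 G_i=\frac1L\int_0^L\prod_{s}\bigl(1-\vartheta(v_s,x_s+t)\bigr)\,dt
 =1-Z_i+Y_i ,
\]
\[
 Z_i=\sum_s\theta_L(v_s,x_s),\qquad
 \theta_L(v,y)=\frac1L\int_0^L\vartheta(v,y+t)\,dt .
\]
By the Bonferroni inequalities and (\ref{m2}), $Y_i\ge0$ and
$\limsup_N\E Y_i\le C\sigma_E(K_i)^2$. The mean of $Z_i$ tends to
$m_i(\vartheta)$, and
\[
 \limsup_N{\rm Var}\,Z_i\le
 m_i(\theta_L^2)+m_i(\theta_L)\,m_i(\theta_L^*-\theta_L)=O(1/L).
\]
Here we used that $\theta_L=O(1/L)$, and that $\theta_L^*=\theta_L$ outside
two intervals of $y$ of bounded length. Since $0\le G_i\le1$, it follows
that
\[
 \limsup_L\ \limsup_N\
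 \Bigl|\E\prod_iG_i-\prod_ie^{-m_i(\vartheta)}\Bigr|
 \le C\sum_i\sigma_E(K_i)^2 .
\]
The second product is the Poisson Laplace functional. Because $d\ge2$, the
measure $\sigma_E$ has no atoms, and the right side tends to zero as
$\kappa\to\infty$.
\qed

\subsection{Shielded Points}

A point $(v,y)$ represents the linearized band $p\mapsto y+v\cdot p$. We say
that a point $(v_*,y_*)$ of a configuration is {\em $(r,\delta)$-shielded}
if
\begin{equation}\label{shield}
 \sum_{(v,y)}\Bigl(1[\,y+v\cdot p\le y_*+\delta\,]
 -1[\,y\le y_*-\delta\,]\Bigr)<0\qquad\text{whenever }|p|=r .
\end{equation}
The sum runs over the whole configuration and has finitely many nonzero
terms. Condition (\ref{shield}) says that fewer bands lie below the level
$y_*$ at each point of a sphere than at its center.

\begin{lemma}\label{bar}
Almost surely, every point of $\Pi$ is $(r,\delta)$-shielded for some
positive integer $r$ and some $\delta>0$.
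\end{lemma}

\proof Fix $E$ such that $\mu=\mu_E$ is finite and nonzero. By
Corollary~\ref{span}, $\int|v\cdot p|\,d\mu\ge c|p|$ with $c>0$. Define
\[
 n(p)=\sum_{(v,y)\in\Pi}\bigl(1[\,y+v\cdot p\le0\,]-1[\,y\le0\,]\bigr),
 \qquad X_r=r^{-1/2}\max_{|p|=r}n(p).
\]
Only the strip $|y|\le rv_0$ contributes to $X_r$. For $r>b^2$, multiply the
intensity on this strip by $1-br^{-1/2}{\rm sgn}\,y$. By the symmetry of
$\mu$, the new mean of $n(p)$ for $|p|=r$ is
\[
 -br^{-1/2}\int|v\cdot p|\,d\mu\le-bc\sqrt r .
\]

For $j$ independent points with a common law, the expected maximum over all
half-spaces of the deviation of the count from its mean is at most
$C_d\sqrt j$. This is the Vapnik--Chervonenkis--Dudley bound
\cite[Section 8.3]{Ve}. Conditioning on the number of points in the strip,
we find that the expected maximum deviation of $n(p)$ from its new mean is
at most $C\sqrt r$, with $C$ independent of $b$ and $r$. We can therefore
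fix $b$ so that $X_r\le-1$ has new probability at least $1/2$. The
likelihood ratio has second moment $\exp(2b^2v_0|\mu|)$. By the
Cauchy--Schwarz inequality, the original probability satisfies
\[
 {\rm Prob}(X_r\le-1)\ge\tfrac14\exp(-2b^2v_0|\mu|).
\]
Thus $\liminf_rX_r\le-1$ with positive probability. This lower limit does
not depend on the points in any bounded strip. By Kolmogorov's zero-one law,
the inequality holds almost surely.

In particular, $n(p)\le-2$ on some sphere of integer radius. Almost surely
no point has $y=0$, and $1[\,y+v\cdot p\le\delta\,]$ is upper semicontinuous
in $(p,\delta)$. Hence, for small $\delta$, the sum in (\ref{shield}) with
$y_*=0$ is at most $-2$ on that sphere. Adding a point $(v_*,0)$ raises the
sum by at most one, so the added point is shielded. Translation invariance
in $y$ and the Mecke formula \cite{LP} finish the proof.
\qed

Count the points with $0<y_*<1$ which are $(r,\delta')$-shielded for some
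integer $r\le R$ and some $\delta'\in(\delta,1)$. Let $\Phi_{R,\delta}$ be
the smaller of this count and $R$. Since $\delta'$ can always be decreased
slightly, $\Phi_{R,\delta}$ is lower semicontinuous under vague convergence
of configurations.

\begin{corollary}\label{count}
For every $\eps>0$, there are $R,\delta,\kappa,L$ such that
\[
 |I|\;\E\,\Phi_{R,\delta}(\xi)>(2\pi)^d\bigl(F_V(M)-\eps\bigr)
\]
for all sufficiently large primes $N$.
\end{corollary}

\proof By Lemma~\ref{bar}, $|I|\,\E\,\Phi_{R,\delta}(\Pi)$ increases to
$\int_I|\mu_E|\,dE=(2\pi)^dF_V(M)$ as $R\to\infty$ and $\delta\to0$. Fix
$R,\delta$ so that the inequality holds for $\Pi$. Suppose that, for every
$\kappa$ and $L$, it fails for infinitely many $N$. Lemma~\ref{poi} gives a
diagonal sequence of these parameters along which the Laplace functionals
converge on a countable dense family of $\varphi$. By (\ref{first}), they
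converge for all $\varphi$. Then $\xi\to\Pi$ in distribution
\cite[Chapter 4]{Ka}, which contradicts lower semicontinuity.
\qed

\section{Separation of Crossing Bands}\label{SC}

For $a\ne0$, the lattice
\[
 \Gamma_a=\{2\pi m:\ m\in\Z^d,\ a\cdot m\equiv0 \bmod N\}
\]
has index $N$ in $2\pi\Z^d$, and its reciprocal lattice is $\Z^d+\Z a/N$.
Let $\widetilde V$ be a smooth $2\pi\Z^d$-periodic potential with bands
$\widetilde\lambda_n$, and regard it as $\Gamma_a$-periodic. Its new Floquet
operator at $k$ is the direct sum of the old ones at the $N$ points
$k_l=k+la/N$. Thus the folded bands $\Lambda_j(k)$ are the numbers
$\widetilde\lambda_n(k_l)$ in increasing order. These bands cross very
often.

Fix $x_0\in\R^d$. A folded state $(j,k)$ is {\em admissible} if every state
$(n,k_l)$ with $\widetilde\lambda_n(k_l)=\Lambda_j(k)$ is simple before
folding and has a Bloch wave which does not vanish at $x_0$. The next lemma
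rests on the rank-one commutator identity of the Calogero--Moser matrix
\cite{M75,KKS}.

\begin{lemma}\label{split}
Let $\mathcal K$ be a compact set of admissible states. There is a smooth,
real, $\Gamma_a$-periodic $W$ such that every state in $\mathcal K$ is simple
for $\widetilde V+\eta W$, for all sufficiently small $\eta>0$.
\end{lemma}

\proof Let $w$ be the sawtooth function on $\Z/N\Z$ whose Fourier
coefficients, $\widehat w(l)=N^{-1}\sum_cw(c)e^{-2\pi ilc/N}$, are
\[
 \widehat w(0)=0,\qquad \widehat w(l)=(1-e^{2\pi il/N})^{-1}\quad(l\ne0).
\]
It is real. Let $\beta\ge0$ be a smooth function of integral $(2\pi)^d$,
supported close to $x_0$, and put
\[
 W(x)=\sum_{m\in\Z^d}w(a\cdot m)\,\beta(x-2\pi m).
\]
Let $A$ be multiplication by $\gamma_l=\tan(\pi l/N)$ on the $l$th summand
of the Floquet space. It commutes with the unperturbed Floquet operators.

For $(j,k)\in\mathcal K$, the eigenspace of $\Lambda_j(k)$ has an
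orthonormal basis of Bloch waves $\psi_l$ with distinct $l$. As the support
of $\beta$ shrinks,
\[
 \langle\psi_l,W\psi_{l'}\rangle
 =\widehat w(l-l')\bigl(\overline{\psi_l(x_0)}\,\psi_{l'}(x_0)+o(1)\bigr).
\]
For $l\ne l'$, we have
$2i(\gamma_l-\gamma_{l'})\widehat w(l-l')=-(1-i\gamma_l)(1+i\gamma_{l'})$.
Set $c_l=(1+i\gamma_l)\psi_l(x_0)$. For $\psi=\sum b_l\psi_l$, we obtain
\begin{equation}\label{cm}
 \langle\psi,2i[A,W]\psi\rangle
 =\sum_l|c_lb_l|^2-\Bigl|\sum_lc_lb_l\Bigr|^2+o(1)\|\psi\|^2 .
\end{equation}
By compactness, the error is uniform and the $|c_l|$ are bounded away from
zero. Fix $\beta$ so that (\ref{cm}) is positive for all $\psi\ne0$ with
$\sum c_lb_l=0$. Then the form (\ref{cm}) cannot vanish on a two-dimensional
subspace of any of these eigenspaces.

Suppose that $(j,k^{(n)})\in\mathcal K$ is multiple for
$\widetilde V+\eta_nW$, where $\eta_n\downarrow0$. Every vector $\psi$ in
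the corresponding eigenspace satisfies the virial identity
\[
 0=\langle\psi,[A,H(k^{(n)})+\eta_nW]\psi\rangle
 =\eta_n\langle\psi,[A,W]\psi\rangle .
\]
Along a subsequence, $k^{(n)}\to k$, and two orthonormal eigenvectors
converge to eigenvectors for $\Lambda_j(k)$. The form (\ref{cm}) vanishes on
the span of the limits, which is a contradiction.
\qed

A state $(j,k)$ of a periodic operator with bands $\Lambda_j$ is
{\em $\eps$-enclosed} if $k$ lies in a closed ball $B$, embedded in the
torus of quasimomenta, such that
\begin{quote}
(i) $\Lambda_j$ is simple on $B$;

(ii) $\max_B\Lambda_j-\min_B\Lambda_j<\eps$ and
$\Lambda_j(k)<\min_{\partial B}\Lambda_j$.
\end{quote}

\begin{theorem}\label{encl}
Let $V$ be flexible, $M\ge1$ and $\eps>0$. Every $C^\infty$ neighborhood of
$V$ contains a potential $V_1$, periodic with respect to some $\Gamma_a$,
whose $\eps$-enclosed states of energy less than $M+\eps$ have mass greater
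than $F_V(M)-\eps$.
\end{theorem}

\proof Take $R,\delta,\kappa,L$ from Corollary~\ref{count}, applied with
$\eps/2$, and put $C=2Rv_0+3$. By unique continuation \cite{Ar}, the zero
set of a Bloch wave has measure zero. By Fubini's theorem, we can choose
$x_0$ such that $\psi_s(x_0)\ne0$ for almost every $s$. Flexibility now
gives potentials $W_i$ and a compact set $K\subset\mathcal S$ of simple
states on which
\[
 \psi_s(x_0)\ne0,\qquad L\sum_i|f_{W_i}-1_{P_i}|<\delta/8 .
\]
Moreover, $|\mathcal S\setminus K|$ can be as small as we please. Define
\[
 \widetilde V=V+N^{-1}\sum_it_iW_i,\qquad
 z_s(p)=N\bigl(\widetilde\lambda_n(k_l+p/N)-E\bigr)\quad\text{for }s=(n,k_l).
\]
As $N\to\infty$, $\widetilde V\to V$ in $C^\infty$, uniformly in the $t_i$.
For large $N$, first order perturbation theory gives
\begin{equation}\label{lin}
 |z_s(p)-y_s-v_s\cdot p|<\delta/4\qquad(s\in K,\ |p|\le R).
\end{equation}
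For these $s$ and $p$, the perturbed state $(n,k_l+p/N)$ is also simple,
and its Bloch wave does not vanish at $x_0$.

We discard two events. The first is that some $la/N$, with $l\ne0$, is
within $2R/N$ of $\Z^d$. It has probability $O(N^{1-d})$. Outside it,
$a\ne0$ and balls of radius $R/N$ are embedded in the folded torus. The
second is that a sampled state in $\mathcal S\setminus K$ has $|y_s|\le C$
or $|z_s(0)|\le C$. By (\ref{first}), it has probability at most
$4C|\mathcal S\setminus K|/|I|$. Let $\mathcal G$ be the event that neither
occurs. Since $\Phi_{R,\delta}\le R$, we can choose $K$ and then $N$ so that
\begin{equation}\label{good}
 |I|\;\E\bigl[\Phi_{R,\delta}(\xi)1_{\mathcal G}\bigr]
 >(2\pi)^d\bigl(F_V(M)-\eps\bigr).
\end{equation}
On $\mathcal G$, every sampled state outside $K$ satisfies
\begin{equation}\label{far}
 |z_s(p)|>Rv_0+3\qquad(|p|\le R).
\end{equation}
This includes the states outside $\mathcal S$, once $N$ is large.

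Suppose that $\mathcal G$ occurs and that $s_*$ is counted by
$\Phi_{R,\delta}$, with radius $r$. Then $s_*\in K$, and $z_*=z_{s_*}(0)$
satisfies $|z_*|<2$. The states outside $K$ contribute nothing to
(\ref{shield}). Using (\ref{lin}) for the states in $K$ and (\ref{far}) for
the others, we get
\[
 \#\{s:z_s(p)\le z_*\}<\#\{s:z_s(0)<z_*\}\qquad(|p|=r).
\]
Let $j$ be the index of $s_*$ in the ordered folded spectrum at $k$. The
right side is at most $j-1$. Hence $\Lambda_j(k+p/N)>\Lambda_j(k)$ for
$|p|=r$. On the ball $B$ of radius $r/N$ about $k$, the band $\Lambda_j$
differs from $\Lambda_j(k)$ by at most $Rv_0/N$. Thus (ii) holds for large
$N$. By (\ref{far}), every state of $\{j\}\times B$ is admissible.

Call a folded state a {\em candidate} if its energy is less than $M+\eps$
and it satisfies the definition of an $\eps$-enclosed state with ``simple''
replaced by ``admissible''. We have shown that $(j,k)$ is a candidate. For a
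given $s$, the condition $0<y_s<1$ restricts $E$ to an interval of length
$1/N$. Therefore
\[
 \int_I\Phi_{R,\delta}(\xi)1_{\mathcal G}\,dE
 \le N^{-1}\,\#\{j:\ (j,k)\text{ is a candidate}\}.
\]
The folded torus has volume $1/N$, so the average of the right side over
$k\in\T$ is $(2\pi)^d$ times the mass of the candidates. By (\ref{good}),
this mass exceeds $F_V(M)-\eps$ for some choice of $a\ne0$ and of the $t_i$.

The candidates form an open set. Choose a compact subset whose mass still
exceeds $F_V(M)-\eps$. Finitely many sets $\{j\}\times B$ serve for all of
its states. Apply Lemma~\ref{split} to their union, and take
$V_1=\widetilde V+\eta W$. For small $\eta$, all the strict inequalities
persist.
\qed

\section{Slowly Varying Potentials}\label{SV}

An enclosed state lies in a valley of depth less than $\eps$. A slowly
varying barrier of height $\eps$ therefore reflects it, with an error
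smaller than any power of the slowness parameter. The number of energy
levels per period grows only like a fixed power. We use the effective
Hamiltonian construction of \cite{GMS,PST}, restricted to the region where
the band is simple.

We recall the facts about the semiclassical Weyl calculus that are needed
\cite[Chapters 7--9]{DS}. Symbols are bounded with all their derivatives and
have expansions in powers of $h$. The composition formula and $L^2$
boundedness also hold for operator-valued symbols \cite{PST}. Suppose that
$\ell$ is a real scalar symbol and that $\ell_0\ge b''>b'$ outside a compact
set. For small $h$, the spectral subspace $\mathcal E$ of $\ell^w$ below
$b'$ then has dimension $O(h^{-d})$, and
\begin{equation}\label{weyl}
 \liminf_{h\to0}\,(2\pi h)^d\dim\mathcal E\ge{\rm vol}\{\ell_0<b'\}.
\end{equation}
An operator whose symbol expansion vanishes near $\{\ell_0\le b'\}$ has norm
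$O(h^\infty)$ on $\mathcal E$.

\begin{theorem}\label{conf}
Let $V_1$ be smooth and $\Gamma_a$-periodic. Suppose that its
$\eps$-enclosed states of energy less than $M+\eps$ have mass greater than
$m$. Then there are $V_2\in\mathcal P$ and an open set
$O\subset(-\infty,M+3\eps)$ such that
\[
 \|V_2-V_1\|_\infty\le\eps,\qquad |O|<\eps,\qquad \nu_{V_2}(O)>m .
\]
Any finite number of derivatives of $V_2-V_1$ of positive order can be made
arbitrarily small.
\end{theorem}

\proof For an enclosed state $(j,k)$, choose $b$ with
$\Lambda_j(k)<b<\min_{\partial B}\Lambda_j$. Let $U\subset B$ be the
component of $\{\Lambda_j<b\}$ which contains $k$. Then
$b-\inf_U\Lambda_j<\eps$ and $b<M+2\eps$. We call $\{j\}\times U$ a valley.
Two valleys are either nested or disjoint. Hence there are finitely many
disjoint valleys whose total mass exceeds $m$. For each of them, choose
$b'<b''<b$ so close to $b$ that the sets $U'=U\cap\{\Lambda_j<b'\}$ still
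have total mass greater than $m$.

Let $Q=(0,1)^d$. Choose a smooth function $\phi$ on $\R^d$ such that
$0\le\phi\le\eps$, the function $\eps-\phi$ has compact support in $Q$, and
\begin{equation}\label{vol}
 (2\pi)^{-d}\,|\{\phi=0\}|\sum|U'|>m .
\end{equation}
Let $\phi_{\rm per}$ be the $\Z^d$-periodic extension of $\phi|_Q$. We take
\[
 V_2(x)=V_1(x)+\phi_{\rm per}(hx),
\]
where $1/h$ is a large multiple of $2\pi N$. The required bounds on
$V_2-V_1$ and its derivatives are immediate.

We construct approximate eigenfunctions for one valley. For a rapidly
decreasing function $g(k)$ with values in $L^2(\R^d/\Gamma_a)$, put
\[
 Jg(x)=(2\pi)^{-d/2}\int e^{ik\cdot x}g(k,x)\,dk .
\]
By Floquet theory, $J$ is isometric on functions supported in $B$, and
$\|Jg\|\le C\|(1+|k|)^dg\|$ in general. Also $H_{V_1}J=JH(k)$ and
$\phi(hx)J=J\phi(ih\nabla_k)$. We therefore quantize symbols of $(k,X)$ with
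$X=ih\nabla_k$, and set $\mathsf H=H(k)+\phi(X)$.

On $U\times\R^d$, we solve
\begin{equation}\label{inter}
 \mathsf H\,\#\,t=t\,\#\,\ell
\end{equation}
in formal power series. Here $\#$ is the Weyl product, $\ell$ is scalar, and
$t$ takes values in $H^2(\R^d/\Gamma_a)$. We start with
$\ell_0=\Lambda_j+\phi$ and $t_0=u(k)$, a smooth normalized eigenvector on
$B$. At order $h^n$, equation (\ref{inter}) reads
\[
 (H(k)-\Lambda_j(k))\,t_n-\ell_nu=r_n ,
\]
where $r_n$ is known from the lower orders. It has a smooth solution because
the eigenvalue is simple. The coefficients do not depend on $X$ for $X$
outside a compact set. The series $\rho=t^*\#t$ is $1+O(h)$. Replace $t$ by
$t\#\rho^{-1/2}$ and $\ell$ by $\rho^{1/2}\#\ell\#\rho^{-1/2}$, with roots
taken for the product $\#$. Then (\ref{inter}) still holds, $t^*\#t=1$, and
$\ell=t^*\#\mathsf H\#t$ is real.

Choose $\chi\in C_c^\infty(U)$, with $0\le\chi\le1$, equal to one on the
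compact set $U\cap\{\Lambda_j\le b''\}$. After Borel summation, define
\[
 T=\chi\,(\chi t)^w,\qquad
 H_{\rm eff}=\bigl(\chi\ell+(1-\chi)b\bigr)^w .
\]
The principal symbol of the self-adjoint operator $H_{\rm eff}$ is at least
$b''$ outside a compact set. The set where it is at most $b'$ is compact,
lies over the support of $\eps-\phi$, and has a neighborhood on which
$\chi=1$. Let $\mathcal E$ be the spectral subspace below $b'$. Choose
$\zeta\in C_c^\infty(Q)$ equal to one near the support of $\eps-\phi$, and
put $S=\zeta(hx)JT$ on $\mathcal E$. All errors caused by $\chi$ and $\zeta$
have symbols which vanish near the above compact set. Hence
\begin{equation}\label{quasi}
 \|H_{V_2}S-SH_{\rm eff}\|=O(h^\infty),\qquad
 \|S-J\chi^2u\|=O(h),\qquad S^*S=1+O(h),
\end{equation}
as operators on $\mathcal E$.

Now take the direct sum over the valleys, and keep the notation
$\mathcal E$, $S$, $H_{\rm eff}$. The ranges of $J\chi^2u$ for disjoint
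valleys are orthogonal. Thus the first and last estimates of (\ref{quasi})
remain valid. Let $O$ be the open $h^{d+1}$-neighborhood of the eigenvalues
of $H_{\rm eff}$ on $\mathcal E$. Its length is at most $Ch$, and it lies
below $M+3\eps$ for small $h$.

The functions in the range of $S$ are supported inside the period cell
$h^{-1}Q$. They belong to the domain of each Floquet operator
$H_{V_2}(\theta)$, realized on this cell with quasiperiodic boundary
conditions. Apply (\ref{quasi}) to an eigenbasis of $\mathcal E$, which has
$O(h^{-d})$ elements. This gives
\[
 \|1_{\R\setminus O}(H_{V_2}(\theta))\,S\|=O(h^\infty),
\]
uniformly in $\theta$. Thus $1_O(H_{V_2}(\theta))S$ is injective, and
$\nu_{V_2}(O)\ge h^d\dim\mathcal E$. By (\ref{weyl}) and (\ref{vol}), this
exceeds $m$ for small $h$.
\qed

\section{Application to Limit-Periodic Potentials}\label{AP}

We first combine the three perturbations.

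\begin{corollary}\label{dense}
Let $V\in\mathcal P$, $M\in\R$ and $\eps_0>0$. Every $C^\infty$ neighborhood
of $V$ contains a $V_2\in\mathcal P$ for which there is an open set $O$ with
\[
 |O|<\eps_0,\qquad \nu_{V_2}\bigl((-\infty,M]\setminus O\bigr)<\eps_0 .
\]
\end{corollary}

\proof A dilation by an integer reduces us to a $2\pi\Z^d$-periodic $V$. By
Lemma~\ref{flex}, we may assume that $V$ is flexible. We may also assume
$M\ge1$. Theorems \ref{encl} and \ref{conf} give $V_2$ in the prescribed
neighborhood, with $\|V_2-V\|_\infty\le2\eps$, and an open set
$O\subset(-\infty,M+3\eps)$ with $|O|<\eps$ and $\nu_{V_2}(O)>F_V(M)-\eps$.
By (\ref{shift}),
\[
 \nu_{V_2}\bigl((-\infty,M]\setminus O\bigr)
 \le F_{V_2}(M+3\eps)-\nu_{V_2}(O)\le F_V(M+5\eps)-F_V(M)+\eps .
\]
Since $F_V$ is continuous, the right side tends to zero with $\eps$.
\qed

We also use the following theorem of Simon \cite[Section 1]{Si}. Consider a
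complete metric space of self-adjoint operators in which convergence implies
strong resolvent convergence. Then the operators with no eigenvalues form a
$G_\delta$ set, and so do the operators with no absolutely continuous
spectrum.

\begin{theorem}\label{main}
Let $d\ge2$ and $\alpha\in\{0,1,\ldots,\infty\}$. There is a dense
$G_\delta$ set of $V\in\mathcal L^\alpha$ such that
\begin{quote}
(i) the density of states $\nu_V$ is a singular continuous measure;

(ii) the spectrum of $H_V$ is purely singular continuous.
\end{quote}
\end{theorem}

\proof Let $\mathcal U_n$ be the set of $V$ for which there is an open $O_n$
with $|O_n|<2^{-n}$ and $\nu_V((-\infty,n]\setminus O_n)<2^{-n}$. By
(\ref{shift}), $\nu_V$ depends vaguely continuously on $V$, and its support
is locally uniformly bounded below. Hence $\mathcal U_n$ is open. It is
dense by Corollary~\ref{dense}. For $V\in\bigcap_n\mathcal U_n$, the measure
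$\nu_V$ is carried by the Lebesgue null set $Z=\limsup_nO_n$.

The set of $V$ with $\sup_{E\le n}\nu_V(\{E\})<1/n$ is also open, and it
contains $\mathcal P$. Baire's theorem now gives (i).

Let $V\in\bigcap_n\mathcal U_n$. Apply (\ref{hull}) to $B=\R\setminus Z$ and
to a sequence of cubes which exhausts $\R^d$. We find that $1_B(H_U)=0$ for
almost every $U$ in the hull of $V$. For these $U$, there is no absolutely
continuous spectrum. The hull is compact in $\mathcal L^\alpha$, since $V$
is a limit there of periodic functions, and Haar measure has full support.
Thus such $U$ occur arbitrarily close to $V$ in $\mathcal L^\alpha$.

The potentials with no absolutely continuous spectrum are therefore dense.
The potentials with no eigenvalues are dense because they include
$\mathcal P$. By Simon's theorem both sets are $G_\delta$, and (ii) follows.
\qed

\section{Conclusion}

We have shown that a generic limit-periodic Schr\"odinger operator has
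purely singular continuous spectrum in every dimension $d\ge2$, as it does
on the line. The result covers all energies, and includes potentials which
are arbitrarily small in $C^\infty$. In particular, the limit-periodic
potentials with a half-line of absolutely continuous spectrum form a meager
set, although they are dense.

The construction confines all but an arbitrarily small mass of states. It
gives no control of the energies of the remaining states. Thus we have
determined the spectral type, but we have not shown that the spectrum has
gaps or has measure zero. The periods are chosen by limiting arguments, and
we obtain no explicit rate of periodic approximation.

\section{Appendix: Density of Flexible Potentials}

We prove Lemma~\ref{flex}. All potentials here are $2\pi\Z^d$-periodic, and
$\langle\,\cdot\,\rangle$ denotes the mean over a cell.

For $m\in\Z^d$ and a positive integer $n_0$, let $\mathcal O(m,n_0)$ be the
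set of smooth $V$ with the following property. There are a smooth real $W$
and a compact set $K\subset\{n\le n_0\}$ of simple states such that
\[
 |\{n\le n_0\}\setminus K|<1/n_0,\qquad
 |f_W(s)-\cos(2\pi m\cdot k)|<1/n_0\quad\text{on }K .
\]
This set is open by perturbation theory. Linear combinations of the cosines
are dense in measure among the even functions. Hence a potential which
belongs to every $\mathcal O(m,n_0)$ is flexible, and it suffices to show
that each of these sets is dense.

Let $V$ be a real trigonometric polynomial. For almost every $k$, the free
eigenvalues $|q+k|^2$, $q\in\Z^d$, are distinct. By Rellich's theorem
\cite[Chapter VII]{Kato}, the eigenvalues of $(D+k)^2+tV$ form analytic
branches in $t\in\R$. They are therefore distinct for all but countably many
$t$. By Fubini's theorem, after multiplying $V$ by a number arbitrarily
close to one, we may assume that almost every state is simple. Fix a compact
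set $K$ of simple states as above. All the estimates below are uniform on
$K$.

For a differential operator $P$ with smooth periodic coefficients, define
\[
 [P](s)=\bigl\langle\,\overline{\psi_s}\,P\psi_s
 +\psi_s\,P\overline{\psi_s}\,\bigr\rangle .
\]
For large $|q|$, the eigenvalue equation gives
$|\widehat u_s(q)|\le C|q|^{-2}\max_{|q'-q|\le C}|\widehat u_s(q')|$. These
Fourier coefficients therefore decay faster than any exponential, and the
Taylor series of $\psi_s$ converge uniformly on bounded sets. Since
$\psi_s(x+2\pi m)=e^{2\pi im\cdot k}\psi_s(x)$, we have
\begin{equation}\label{taylor}
 \frac12\sum_{j=0}^J\frac{1}{j!}\bigl[(2\pi m\cdot\nabla)^j\bigr]
 \longrightarrow\cos(2\pi m\cdot k)\qquad(J\to\infty).
\end{equation}

Fix $J$. Choose a finite set $\mathcal Q\subset\Z^d\setminus\{0\}$ such that,
for each $r\le J$, the powers $(q\cdot D)^r$ with $q\in\mathcal Q$ span the
homogeneous constant coefficient operators of order $r$. Let
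$\mathcal F=\{\pm lq:\ q\in\mathcal Q,\ 1\le l\le J+1\}$. For a large
integer $\omega$, put
\[
 V_\omega=V+\eta\sum_{q\in\mathcal F}e^{i\omega q\cdot x},\qquad
 \eta=\omega^{-b},\quad b\ge J+3 .
\]
By fixing $b$ large enough, we make $V_\omega\to V$ in any prescribed
$C^\alpha$ norm, $\alpha<\infty$. We claim that, for every $P$ of order at
most $J$, there are smooth periodic functions $W_\omega$ with
\begin{equation}\label{claim}
 \bigl\langle W_\omega|\psi_{s,\omega}|^2\bigr\rangle\longrightarrow[P](s)
 \qquad(\omega\to\infty),
\end{equation}
where $\psi_{s,\omega}$ is the Bloch wave of $V_\omega$.

Define differential operators, independent of $s$, by
\[
 P_{-1,q}=0,\qquad P_{0,q}=|q|^{-2},\qquad
 |q|^2P_{r,q}=-2(q\cdot D)P_{r-1,q}-[H_V,P_{r-2,q}] .
\]
By induction, $P_{r,q}$ has order $r$ and principal part
$|q|^{-2r-2}(-2q\cdot D)^r$. It also satisfies
$P_{r,lq}=l^{-2-r}P_{r,q}$ for $l>0$, and
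$\overline{P_{r,-q}\,g}=P_{r,q}\,\overline g$. Put
\[
 g_q=\sum_{r=0}^{J+2}\omega^{-2-r}P_{r,q}\psi_s .
\]
The recursion and the equation $H_V\psi_s=\lambda(s)\psi_s$ give
\[
 (H_V-\lambda(s))\bigl(e^{i\omega q\cdot x}g_q\bigr)
 =e^{i\omega q\cdot x}\psi_s+O(\omega^{-J-3}).
\]
The component of $e^{i\omega q\cdot x}g_q$ along $\psi_s$ is
$O(\omega^{-\infty})$. The reduced resolvent is uniformly bounded on $K$.
First order perturbation theory therefore gives, in $L^2$ of a cell and with
a suitable phase,
\[
 \psi_{s,\omega}=\psi_s-\eta\sum_{q\in\mathcal F}e^{i\omega q\cdot x}g_q
 +O(\eta\,\omega^{-J-3}).
\]
Now let $w$ be smooth and periodic, and let $q\in\mathcal F$. Oscillating
terms have mean $O(\omega^{-\infty})$, so
\begin{equation}\label{expand}
 -\frac{\omega^2}{\eta}
 \bigl\langle w\,e^{-i\omega q\cdot x}|\psi_{s,\omega}|^2\bigr\rangle
 =\sum_{r=0}^J\omega^{-r}[wP_{r,q}](s)+O(\omega^{-J-1}).
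\end{equation}
For $q\in\mathcal Q$, apply (\ref{expand}) to $q,2q,\ldots,(J+1)q$. The
matrix $(l^{-2-r})$ is invertible by the Vandermonde formula, so a linear
combination isolates each term on the right. After multiplication by
$\omega^r$, the error is $O(\omega^{r-J-1})$. This proves (\ref{claim}) for
$P=wP_{r,q}$. By induction on the order, these operators span all periodic
differential operators of order at most $J$. The claim follows.

Choose $J$ so that the error in (\ref{taylor}) is less than $1/n_0$, and
apply (\ref{claim}) to the left side of (\ref{taylor}). This function is
real, so we may replace $W_\omega$ by its real part. Then
$V_\omega\in\mathcal O(m,n_0)$ for large $\omega$. Thus $\mathcal O(m,n_0)$
is dense, and Lemma~\ref{flex} is proved.
\qed

\end{document}
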